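\documentclass[a4paper,11pt]{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theo}{Theorem}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rst}{Result}
\renewcommand*{\therst}{\Alph{rst}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dv}{div}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\rin}{\rho^{\mathrm{in}}}
\newcommand{\rout}{\rho^{\mathrm{out}}}

\title{Local Laws for Coulomb Gases up to the Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
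We prove local laws for Coulomb gases that hold up to and across the boundary of the droplet. The energy in a ball is at most of the order of its volume, with exponential tails, at every scale down to the distance between particles. The result covers all dimensions $d\geq2$, all fixed temperatures, and ground states. Such laws were known at distances from the edge that grow like a power of the number of particles. We deduce bounds on discrepancies, holes and smooth linear statistics at the edge. In the plane, these statistics have fluctuations of order one at all scales.
\end{abstract}

\section{Introduction}

We study the local distribution of energy and charge near the edge of a Coulomb gas. In units where neighboring particles are at distance of order one, the energy of a configuration $X=(x_1,\ldots,x_N)\in(\R^d)^N$ is
\begin{equation}\label{ham}
H(X)=\frac12\sum_{i\neq j}g(x_i-x_j)-\sum_i g*\mu(x_i)+\frac12\int (g*\mu)\,\mu+\sum_i\zeta(x_i),
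\end{equation}
and the Gibbs measure at inverse temperature $\beta$ is
\[
d\PP(X)=Z^{-1}e^{-\beta H(X)}\,dX .
\]
Here $g$ is the standard fundamental solution of $-\Delta$. The density $\mu$ has mass $N$ and is carried by a compact set $\Sigma$, the droplet, of size $L=N^{1/d}$. The confinement $\zeta\geq0$ vanishes on $\Sigma$. A \emph{local law} states that the energy in a ball of radius $R$ is $O(R^d)$ with very high probability, uniformly in $N$. We are interested in balls that meet $\partial\Sigma$.

The total energy is $O(N)$ by the work of Sandier and Serfaty \cite{SS} and of Rougerie and Serfaty \cite{RS}. Local bounds for ground states were obtained in \cite{RNS,PRN}. At positive temperature and in the plane, Lebl\'e \cite{Leble} and Bauerschmidt, Bourgade, Nikula and Yau \cite{BBNY} proved local laws at mesoscopic scales. Armstrong and Serfaty \cite{AS} then reached the microscopic scale in every dimension. Local laws are the basic input for the analysis of mesoscopic fluctuations \cite{LS,BBNY2,Serfaty}.

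All these local laws concern the bulk of the droplet. Theorem 1 of \cite{AS} requires, for fixed $\beta$ and in our units, a distance at least $CN^{1/(d+2)}$ from $\partial\Sigma$. In the plane this leaves out a layer about $N^{1/4}$ particles thick. The edge case is raised among the open questions in \cite[Section 1.4]{Leble}. The fluctuation theory has the same limitation: in \cite{LS}, a test function may meet $\partial\Sigma$ only if it is macroscopic.

Three kinds of results are available at the edge. At the determinantal temperature in the plane, the behavior is known in detail \cite{AHM,HW}. In the plane with $\beta\geq c\log N$, weighted polynomials give equidistribution and discrepancy bounds \cite{AOC,AR,MR}. For general $\beta$, Ameur \cite{Ameur} in the plane and Thoma \cite{Thoma1,Thoma2} in all dimensions proved confinement estimates, and Thoma also proved microscopic upper bounds on the density that hold everywhere. These last results are one-sided. They do not bound the electric field, and they do not exclude a deficit of particles along the edge.

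In this paper we remove the restriction on the distance to the edge, for all $d\geq2$ and all $\beta$ bounded away from zero.

\subsection{Framework}

Fix $d\geq2$, $0<\alpha\leq1$, $\Lambda\geq1$ and $\beta_0>0$. Put $\delta(x)=\dist(x,\Sigma)$. We make three assumptions.
\begin{description}
\item[(H1)] The compact set $\Sigma$ lies in $B_{\Lambda L}(0)$. For every $z\in\partial\Sigma$ there is a unit vector $n_z$ such that, whenever
\[
|(x-z)\cdot n_z|>\Lambda\bigl(1+|x-z|^{1+\alpha}L^{-\alpha}\bigr),
\]
we have $x\in\Sigma$ if and only if $(x-z)\cdot n_z<0$.
\item[(H2)] The density $\mu$ has mass $N$ and vanishes outside $\Sigma$. For $x,y\in\Sigma$,
\[
\Lambda^{-1}\leq\mu(x)\leq\Lambda,\qquad|\mu(x)-\mu(y)|\leq\Lambda(|x-y|/L)^\alpha .
\]
\item[(H3)] The Borel function $\zeta:\R^d\to[0,\infty]$ vanishes on $\Sigma$, and $\zeta\geq\Lambda^{-1}L^2\log(1+\delta^2/L^2)$.
\end{description}
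We always take $\beta_0\leq\beta\leq\infty$, and $N$ so large that $L\geq20$ and $\beta_0L^2\geq2\Lambda d$. Then
\begin{equation}\label{zeta}
\zeta\geq c\min(\delta,L)^2,\qquad\int e^{-\beta_0\zeta/2}\leq CL^d .
\end{equation}
When $\beta=\infty$, $\PP$ is the Dirac mass at an arbitrary minimizer of $H$, and $e^{-\beta T}=0$ for $T>0$.

This framework contains the usual gas in an external potential $V$, whose energy is $\frac12\sum_{i\ne j}g(x_i-x_j)+L^2\sum_iV(x_i/L)$. Let $\mu_V$ be the equilibrium density, and let $\zeta_V=g*\mu_V+V-c_V$ be normalized to vanish on its support. Up to a constant, this energy is \eqref{ham} with $\mu=\mu_V(\cdot/L)$ and $\zeta=L^2\zeta_V(\cdot/L)$. Our assumptions hold if $\supp\mu_V$ is the closure of a bounded $C^{1,\alpha}$ open set, $\Delta V$ is positive and $C^{0,\alpha}$ on $\supp\mu_V$, and $\zeta_V\geq c\log(1+\dist(\cdot,\supp\mu_V)^2)$. The basic example is $V(x)=|x|^2$. The minimizers are the weighted Fekete configurations. The choice $\zeta=\infty$ outside $\Sigma$ gives the jellium in a container.

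Fix a smooth radial probability density $\eta$ compactly supported in $B_{1/2}(0)$, and set
\[
\rho=\sum_i\eta(\cdot-x_i),\qquad h=g*(\rho-\mu),\qquad w=g-g*\eta*\eta .
\]
By Newton's theorem, $w$ is nonnegative and vanishes outside $B_1(0)$. The \emph{local energy} is the nonnegative measure
\[
\cE(U)=\frac12\int_U|\nabla h|^2+\sum_{x_i\in U}\Bigl(\zeta(x_i)+\frac12\sum_{j\neq i}w(x_i-x_j)\Bigr).
\]
It accounts for the electric field of the smeared charges, the confinement and the short range repulsion. It plays the role of the local energy of \cite{AS}, where the charges are smeared at nearest neighbor distances instead.

\subsection{Outline of the main results}

\begin{rst}[local law, Theorem \ref{main}]\label{rA}
There is $C$ such that for all $x$ with $\delta(x)\leq L$, all $R\geq1$ and all $T>0$,
\[
\PP\bigl(\cE(B_R(x))>C(R^d+T)\bigr)\leq e^{-\beta T}.
\]
\end{rst}

Let $\cN(U)$ be the number of particles in $U$.

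\begin{rst}[discrepancy and holes, Corollary \ref{disc}]\label{rB}
For all $R,t\geq1$ and every convex set $U\subset\{\delta\leq L\}$ of diameter at most $R$,
\[
\PP\bigl(|\cN(U)-\mu(U)|>CtR^{d-1}\bigr)\leq e^{-\beta t^2}.
\]
For all $x\in\Sigma$, including $x\in\partial\Sigma$, and all $C\leq R\leq L$,
\[
\PP\bigl(\cN(B_R(x))=0\bigr)\leq e^{-c\beta R^{d+2}}.
\]
\end{rst}

The constants in Results \ref{rA} and \ref{rB} depend only on $d$, $\alpha$, $\Lambda$, $\beta_0$ and $\eta$. For ground states these bounds are deterministic.

\begin{rst}[rigidity, Theorem \ref{rigid}]\label{rC}
Assume that $\alpha=1$ and $\Sigma=L\Sigma_0$, where $\Sigma_0$ is the closure of a bounded connected $C^3$ domain. Let $z\in\partial\Sigma$ and $1\leq R\leq L$. Let $\varphi\in C^3_c(B_R(z))$ satisfy $|\nabla^k\varphi|\leq R^{-k}$ for $0\leq k\leq3$. Then for all $1\leq p<\infty$,
\[
\Bigl(\EE\Bigl|\sum_i\varphi(x_i)-\int\varphi\mu\Bigr|^p\Bigr)^{1/p}\leq C_pR^{d-2}.
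\]
\end{rst}

The constant $C_p$ depends in addition on $p$ and $\Sigma_0$. The order $R^{d-2}$ is the one obtained in the bulk in \cite{Serfaty}. Unlike \cite{AS,Serfaty}, we do not follow the constants as $\beta\to0$.

\subsection{Comments and strategy of proof}

\begin{description}
\item[an unscreened mode] At large scales the droplet acts as a conductor. In the bulk, a large field on the boundary of a ball is screened, so the energy density improves from one scale to the next. At the edge, the potential $a\,((x-z)\cdot n_z)_+$ is constant in the conductor, harmonic outside it, and has the same energy density at all scales. Losing a constant factor on $a$ at each scale would cost a power of $L/R$.
\item[lack of structure] Little is known about the arrangement of the particles along the edge, and we use no information on it. By (H1), the boundary itself may be arbitrarily rough at the microscopic scale.
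\end{description}

\paragraph*{Strategy of proof.}
We treat Result \ref{rA} as a large scale boundary Lipschitz estimate for $h$. The scheme of improvement and iteration is that of Avellaneda and Lin \cite{AL}. Comparison with a flat half-space down to the scale of an unstructured boundary is due to Kenig and Prange \cite{KP}, and iteration with summable errors is used in the form of Armstrong and Shen \cite{ASh}.

In our setting $h$ satisfies no boundary condition and no closed equation. We replace these by two inequalities that hold with high probability. The first comes from moving the particles slightly. It shows that local averages of $\nabla h$ are small in $\Sigma$, with a power rate. The Dirichlet condition thus holds approximately, and the increments of $a$ are summable over the scales. The second comes from resampling the particles in a ball. It gives a Caccioppoli inequality, which bounds the whole energy by the oscillation of $h$. Its error is of the order of the volume, but this error does not accumulate.

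\subsection{Overview of the paper}

Section \ref{secprelim} collects deterministic facts, and Section \ref{secvar} contains the two inequalities just mentioned. The local law is proved in Section \ref{secin} for balls centered in $\Sigma$ and in Section \ref{secout} for the remaining balls. Results \ref{rB} and \ref{rC} are proved in Section \ref{secfluct}.

\subsection{Further notations}

The letters $C,c$ denote positive constants depending only on $d,\alpha,\Lambda,\beta_0,\eta$. We write $B_r=B_r(0)$, $\eta_r=r^{-d}\eta(\cdot/r)$ and $\cE^+(U)=\cE(U)+|U|$. The norm of $L^2(\R^d)$ is $\|\cdot\|$, and that of $L^p(\PP)$ is $\|\cdot\|_p$. The push-forward by a map $\Phi$ is $\Phi_\#$.

\section{Preliminaries}\label{secprelim}

\subsection{The electric energy}

Let $f=g-g*\eta$ and $c_\eta=\frac12g*\eta*\eta(0)$. The function $f$ is nonnegative, vanishes outside $B_{1/2}$ and belongs to $W^{1,1}(\R^d)$. Since $\rho-\mu$ has mass zero, $\|\nabla h\|^2=\int h(\rho-\mu)$. Expanding this gives
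\begin{equation}\label{split}
H(X)=\cE(\R^d)-\sum_if*\mu(x_i)-Nc_\eta .
\end{equation}
We will often use that gradients minimize the energy for a given charge:
\begin{equation}\label{proj}
\nabla v,\ E\in L^2(\R^d)\ \text{ and }\ \dv E=\Delta v\quad\text{imply}\quad\|\nabla v\|\leq\|E\|.
\end{equation}

A set $Q$ of sufficiently small diameter satisfies $\cN(Q)(\cN(Q)-1)\leq\cE(Q)$, because $w\geq2$ near the origin. Hence
\begin{equation}\label{count}
\cN(B_3(y))^2\leq C\cE^+(B_3(y)).
\end{equation}
Integrating in $y$, we obtain for every Borel set $U$
\begin{equation}\label{count2}
\cN(U)+\int_U\rho^2\leq C\cE^+(U+B_4).
\end{equation}

We also record a consequence of (H1):
\begin{equation}\label{ball}
\text{if $x\in\Sigma$ and $C\leq r\leq L$, then $\Sigma\cap B_r(x)$ contains a ball of radius $cr$.}
\end{equation}
Indeed, either $B_{r/2}(x)\subset\Sigma$, or $B_{r/2}(x)$ contains some $z\in\partial\Sigma$. In the second case take $B_{cr}(z-2crn_z)$ with $c$ small.

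\subsection{Replacing particles}

Let $H(X)<\infty$, and let $I$ be a set of $k$ indices. Let $\nu_1,\ldots,\nu_k$ be bounded probability densities vanishing outside $\Sigma$, and put $\nu=\sum_j\nu_j$. Replace the points $(x_i)_{i\in I}$ by independent points with laws $\nu_1,\ldots,\nu_k$, and let $\overline H$ be the expected energy of the new configuration. Set
\[
\rin=\sum_{i\in I}\eta(\cdot-x_i),\qquad\rout=\rho-\rin,\qquad h^\nu=g*(\rout+\nu-\mu),
\]
\[
W_I=\frac12\sum_{i\in I}\Bigl(\zeta(x_i)+\sum_{j\neq i}w(x_i-x_j)\Bigr).
\]
The computation that gave \eqref{split} now gives
\[
\overline H=\frac12\|\nabla h^\nu\|^2+\frac12\sum_{\substack{i,j\notin I\\ i\neq j}}w(x_i-x_j)+\sum_{i\notin I}\bigl(\zeta+f*(\nu-\mu)\bigr)(x_i)-(N-k)c_\eta-\frac12\sum_{j=1}^k\int(g*\nu_j)\nu_j .
\]
We subtract this from \eqref{split} and use $f*\mu\leq C$ and $g(x)\geq-|x|$. The result is
\begin{multline}\label{replace}
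H(X)-\overline H\geq\frac12\|\nabla h\|^2-\frac12\|\nabla h^\nu\|^2+W_I+\frac12\sum_{i\in I}\zeta(x_i)\\
-Ck-\sum_{i\notin I}f*\nu(x_i)-\sum_{j=1}^k\diam\supp\nu_j .
\end{multline}

\section{Two variational inequalities}\label{secvar}

Given a set $U$ and a configuration $X$, call a function $\nu$ \emph{admissible} if
\[
0\leq\nu\leq2\Lambda\one_{U\cap\Sigma},\qquad\int\nu=\cN(U).
\]

\begin{lem}[resampling]\label{resample}
Let $U$ be a ball of radius $t\geq1$, or let $U=\R^d$ and $t=L$. Let $T>0$ and $I=\{i:x_i\in U\}$. There is an event of probability at least $1-e^{-\beta T}$ on which, for all admissible $\nu$,
\begin{equation}\label{resampleq}
\frac12\|\nabla h\|^2+W_I\leq\frac12\|\nabla h^\nu\|^2+Ct^d+C\cN\bigl((U+B_1)\setminus U\bigr)+T .
\end{equation}
\end{lem}

With $U=\R^d$ and $\nu=\mu$ we recover the global bound of \cite{SS,RS}:
\begin{equation}\label{global}
\PP\bigl(\cE(\R^d)>CL^d+2T\bigr)\leq e^{-\beta T}.
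\end{equation}

For a Lipschitz vector field $\psi$ and $s>0$, put
\[
m_s(x)=\operatorname*{ess\,sup}_{B_s(x)}\bigl(|D\psi|+|\psi|^2+L^{-\alpha}|\psi|\bigr).
\]

\begin{lem}[transport]\label{transport}
Assume that $\|\psi\|_{L^\infty}+\|D\psi\|_{L^\infty}\leq1/2$ and $\supp\psi+B_4\subset\Sigma$. For every $T>0$, with probability at least $1-2e^{-\beta T}$,
\begin{equation}\label{transporteq}
\Bigl|\int\mu\,\psi\cdot\nabla h\Bigr|\leq C\int m_6\,d\cE^++T .
\end{equation}
\end{lem}

Lemma \ref{resample} is a conditional mean field bound, of the kind used in \cite{BBNY}. Lemma \ref{transport} is a local version of the transport method of \cite{LS,Serfaty}. We give full proofs, since we need these particular forms.

\subsection{Proof of Lemma \ref{resample}}

Let $\nu$ be admissible and $k=\cN(U)$. Then $k\leq Ct^d$, and we may assume $k\geq1$. Cover $U\cap\Sigma$ by at most $Ct^d$ disjoint unit cubes $Q_1,Q_2,\ldots$, with consecutive cubes adjacent. Let $s_l$ be the mass of $\nu$ in the first $l$ cubes, and define
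\[
\nu_j=\sum_{l:\,s_l>s_{l-1}}\frac{|[s_{l-1},s_l]\cap[j-1,j]|}{s_l-s_{l-1}}\,\nu\one_{Q_l},\qquad1\leq j\leq k .
\]
These are probability densities with sum $\nu$. Each is carried by a block of consecutive cubes, and successive blocks share at most one cube. Hence $\sum_j\diam\supp\nu_j\leq Ct^d$. Moreover $f*\nu\leq C\one_{U+B_1}$. By \eqref{replace}, it suffices to show that with probability at least $1-e^{-\beta T}$,
\begin{equation}\label{goal}
H(X)-\frac12\sum_{i\in I}\zeta(x_i)\leq\overline H+Ct^d+T\quad\text{for all admissible }\nu.
\end{equation}
This is clear for minimizers, so let $\beta<\infty$.

Condition on $I$ and on the particles outside $U$. The other particles then have density $Z_*^{-1}e^{-\beta H}$ on $U^k$. Define $F$ by $Z_*=k!\,(2\Lambda)^{-k}e^{-\beta F}$. The symmetrization $\pi$ of $\nu_1\otimes\cdots\otimes\nu_k$ satisfies $\pi\leq\nu^{\otimes k}/k!\leq(2\Lambda)^k/k!$. By Jensen's inequality,
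\[
e^{-\beta F}\geq\int_{U^k}e^{-\beta H}\pi\geq e^{-\beta\overline H}.
\]
Thus $F\leq\overline H$ for all admissible $\nu$. Let $v=\int_Ue^{-\beta\zeta/2}$, so that $v\leq Ct^d$ by \eqref{zeta}. The conditional probability that the left side of \eqref{goal} exceeds $F+T'$ is at most
\[
Z_*^{-1}e^{-\beta(F+T')}v^k=e^{-\beta T'}\frac{(2\Lambda v)^k}{k!}\leq e^{-\beta T'+2\Lambda v}.
\]
Taking $T'=T+2\Lambda v/\beta_0$ proves \eqref{goal}. \qed

\subsection{Proof of Lemma \ref{transport}}

The map $\Phi=\mathrm{id}+\psi$ is a bi-Lipschitz bijection of $\R^d$. Write $\Phi X=(\Phi(x_i))_i$. We claim that
\begin{equation}\label{expand}
H(\Phi X)-H(X)\leq\int\mu\,\psi\cdot\nabla h+C\int m_6\,d\cE^+ .
\end{equation}
All error terms below are controlled by the following consequence of \eqref{count}:
\begin{equation}\label{errors}
\sum_im_2(x_i)\,\cN(B_2(x_i))\leq C\int m_3(y)\,\cN(B_3(y))^2\,dy\leq C\int m_6\,d\cE^+ .
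\end{equation}

\paragraph*{The field.}
Let $\rho'$ and $h'$ be the density and potential of $\Phi X$. Decompose
\[
\rho'-\mu=\Phi_\#(\rho-\mu)+(\Phi_\#\mu-\mu)+(\rho'-\Phi_\#\rho).
\]
We write the three terms as $-\dv E_1$, $-\dv E_2$ and $-\dv E_3$. For the first, take
\[
E_1\circ\Phi=\frac{D\Phi\,\nabla h}{\det D\Phi}.
\]
For the other two, use the identity
\[
(\Phi_1)_\#q-(\Phi_0)_\#q=-\dv\int_0^1(\Phi_s)_\#(q\,\partial_s\Phi_s)\,ds .
\]
With $q=\mu$ and $\Phi_s=\mathrm{id}+s\psi$ it defines $E_2$, and (H2) gives
\[
|E_2\circ\Phi-\mu\psi|+|E_2\circ\Phi|^2\leq Cm_2 .
\]
With $q=\eta(\cdot-x_i)$ and $\Phi_s=\mathrm{id}+(1-s)\psi+s\psi(x_i)$, summed over $i$, it defines $E_3$. The velocity is $\psi(x_i)-\psi$, so
\[
|E_3(\Phi(x))|\leq Cm_2(x)\,\cN(B_2(x)).
\]
Now use \eqref{proj}, change variables by $\Phi$ and expand the square. Since $m_2\leq1$,
\begin{align*}
\frac12\|\nabla h'\|^2&\leq\frac12\|E_1+E_2+E_3\|^2\\
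&\leq\frac12\|\nabla h\|^2+\int\mu\,\psi\cdot\nabla h+C\int m_2(x)\bigl(1+|\nabla h(x)|^2+\cN(B_2(x))^2\bigr)\,dx .
\end{align*}

\paragraph*{The other terms of \eqref{split}.}
The particles that move stay in $\Sigma$, so $\sum_i\zeta(x_i)$ is unchanged. Since $\nabla f$ is integrable with mean zero, (H2) gives $|\nabla f*\mu|\leq CL^{-\alpha}$ on $\supp\psi+B_1$. Therefore $f*\mu(x_i)$ changes by at most $Cm_2(x_i)$. The term $w(x_i-x_j)$ changes only if $|x_i-x_j|<2$. In that case, as $|\nabla w(x)|\leq C|x|^{1-d}$, the change is at most
\[
Cm_2(x_i)|x_i-x_j|^{2-d}\leq Cm_2(x_i)\bigl(1+w(x_i-x_j)\bigr).
\]
Together with \eqref{errors}, this proves \eqref{expand}.

\paragraph*{Conclusion.}
For $\beta<\infty$, a change of variables gives
\[
\EE\Bigl[e^{-\beta(H(\Phi X)-H(X))}\prod_i\det D\Phi(x_i)\Bigr]\leq1 .
\]
By Markov's inequality, with probability at least $1-e^{-\beta T}$,
\[
H(\Phi X)-H(X)\geq-T+\beta^{-1}\sum_i\log\det D\Phi(x_i)\geq-T-C\sum_im_2(x_i).
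\]
For minimizers the left side is nonnegative. We combine this with \eqref{expand} and \eqref{errors}, and repeat the argument for $-\psi$. \qed

\section{Local law in the droplet and on its boundary}\label{secin}

\begin{prop}\label{inside}
There is $C$ such that for all $x\in\Sigma$ and all $R\geq1$,
\begin{equation}\label{insideq}
\PP\bigl(\cE(B_R(x))>CR^d\bigr)\leq e^{-\beta R^d}.
\end{equation}
\end{prop}

The proof rests on three lemmas: improvement, a Caccioppoli inequality, and iteration. We first introduce the objects that appear in them.

\paragraph*{The flat model.}
Call $B_r(z)$ a \emph{boundary ball} if $z\in\partial\Sigma$, and an \emph{interior ball} if $B_r(z)\subset\Sigma$.

For a boundary ball, choose coordinates so that $n_z=e_d$, and let $\Pi=\{y_d<0\}$. A \emph{model function} is a function $v=b+v_0\one_{y_d>0}\in L^1(B_{1/2})$, where $b\in\R$ and $v_0$ is harmonic in $B_{1/2}$ and odd in $y_d$. Let $\mathcal P$ be the space of functions $b+a(y_d)_+$ with $a,b\in\R$. For an interior ball, let $\Pi=\R^d$, and let both the model functions and $\mathcal P$ consist of the constants, so that $a=0$.

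In both cases the model functions form a closed subspace of $L^1(B_{1/2})$ containing $\mathcal P$. By the interior estimates for harmonic functions, they satisfy, for $\theta\leq1/4$,
\begin{align}
\|\nabla v\|_{L^\infty(B_{1/4})}&\leq C\min_{b\in\R}\|v-b\|_{L^1(B_{1/2})},\label{model1}\\
\min_{p\in\mathcal P}\|v-p\|_{L^\infty(B_\theta)}&\leq C\theta^2\min_{p\in\mathcal P}\|v-p\|_{L^1(B_{1/2})}.\label{model2}
\end{align}
We set
\[
h_r(y)=\frac{h(z+ry)}r,\qquad D(r)=\min_{p\in\mathcal P}\fint_{B_1}|h_r-p|,\qquad A(r)=\min_{b\in\R}\fint_{B_1}|h_r-b| .
\]

\paragraph*{The good event.}
Given $R\geq1$ and $M\geq1$, put
\[
\omega=\omega(r)=M^{1/\alpha}\frac Rr+\Bigl(\frac rL\Bigr)^\alpha,\qquad\eps=\omega^{1/(2d+2)},\qquad T=R^{d-1}r .
\]
We only consider radii with $\omega\leq\omega_0$, where $\omega_0$ is a small constant. For these,
\begin{equation}\label{small}
\frac1r\leq\frac\omega M,\qquad L^{-\alpha}\leq\frac\omega M,\qquad T\leq\omega r^d .
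\end{equation}
By (H1), for $y\in B_1$ at distance at least $\eps$ from $\partial\Pi$,
\begin{equation}\label{flat}
z+ry\in\Sigma\quad\text{if and only if}\quad y\in\Pi .
\end{equation}
Let $G(z,r)$ be the intersection of the following events, all with the value of $T$ above:
\begin{itemize}
\item the events of Lemma \ref{resample} for $U=B_t(z)$, where $t\in[1,r]$ is an integer;
\item the events of Lemma \ref{transport} for the vector fields
\begin{equation}\label{fields}
\psi(x)=\Bigl(\frac\omega M\Bigr)^{1/2}\eta\Bigl(\frac{x-x_0}{\eps r}\Bigr)e_l,
\end{equation}
where $1\leq l\leq d$, $x_0\in\mathbb Z^d\cap B_{7r/8}(z)$ and $B_{\eps r}(x_0)\subset\Sigma$.
\end{itemize}
Lemma \ref{transport} applies to these fields when $\omega_0$ is small, because $\eps r\geq\eps/\omega$ is then large. We have
\begin{equation}\label{probG}
\PP\bigl(G(z,r)^c\bigr)\leq Cr^de^{-\beta R^{d-1}r}.
\end{equation}
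In the next two lemmas, $B_r(z)$ is a boundary or an interior ball, and we assume
\begin{equation}\label{hyp}
\omega(r)\leq\omega_0,\qquad X\in G(z,r),\qquad\cE(B_r(z))\leq Mr^d .
\end{equation}
No constant depends on $M$ or $R$.

\begin{lem}[improvement lemma]\label{improve}
There are $\omega_0,\sigma>0$, $0<\theta\leq1/9$ and $C$ such that \eqref{hyp} implies
\begin{equation}\label{approx}
\|h_r-v\|_{L^1(B_{1/2})}\leq C\sqrt M\,\omega^\sigma
\end{equation}
for some model function $v$, and
\begin{equation}\label{decay}
D(\theta r)\leq\tfrac12D(r)+C\sqrt M\,\omega^\sigma .
\end{equation}
\end{lem}

\begin{lem}[Caccioppoli inequality]\label{cacc}
There is $C_1$ with the following property. For every $\kappa>0$ there is $\omega_1>0$ such that \eqref{hyp} and $\omega(r)\leq\omega_1$ imply
\[
\cE(B_{r/9}(z))\leq\bigl(C_1(1+A(r)^2)+\kappa M\bigr)r^d .
\]
\end{lem}

\begin{lem}[iteration lemma]\label{iterate}
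There is $0<c_*<1$ with the following property. Let $M_0\geq1$ and $1\leq R\leq r_0\leq c_*L$, and let $B_{r_0}(z)$ be a boundary or an interior ball. Outside an event of probability at most $e^{-\beta R^d}$,
\[
\cE(B_{r_0}(z))\leq M_0r_0^d\quad\text{implies}\quad\cE(B_R(z))\leq CM_0^{1+d/\alpha}R^d .
\]
\end{lem}

\subsection{Proof of Lemma \ref{improve}}

Let $u=h_r/\sqrt M$ and $u_\eps=u*\eta_\eps$. Then $\int_{B_1}|\nabla u|^2\leq2$.

\paragraph*{First step: the potential is almost constant in the droplet.}
For the fields \eqref{fields}, the inequalities \eqref{small} give $m_6\leq C(\omega/M)\one_{B_r(z)}$. So the right side of \eqref{transporteq} is at most $C\omega r^d$. By (H2), replacing $\mu$ by $\mu(x_0)$ on the left side also costs at most $C\omega r^d$. Since
\[
\int\psi\cdot\nabla h=\omega^{1/2}(\eps r)^d\,\partial_lu_\eps\Bigl(\frac{x_0-z}r\Bigr),
\]
we obtain $|\nabla u_\eps|\leq C\omega^{1/2}\eps^{-d}=C\eps$ at the points $(x_0-z)/r$.

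These points lie on a lattice of mesh $1/r\leq\omega$, and $|\nabla^2u_\eps|\leq C\eps^{-d-1}$ in $B_{7/8}$. In view of \eqref{flat}, it follows that $|\nabla u_\eps|\leq C\eps$ in the convex set
\[
\Gamma=\{y\in B_{3/4}:B_{3\eps}(y)\subset\Pi\}.
\]
Hence $|u_\eps-b|\leq C\eps$ in $\Gamma$ for some $b\in\R$, and
\begin{equation}\label{const}
\|u-b\|_{L^1(\Gamma)}\leq C\eps .
\end{equation}
This proves \eqref{approx} for an interior ball. From now on $z\in\partial\Sigma$.

By the Cauchy--Schwarz inequality,
\begin{equation}\label{layer}
\int_{B_1\cap\{|y_d|<5\eps\}}|\nabla u|\leq C\eps^{1/2}.
\end{equation}
Write $y=(y',y_d)$. On the slab $\{|y'|<2/3,\ -4\eps<y_d<-3\eps\}\subset\Gamma$, the integral of $|u-u_\eps|$ is thus at most $C\eps^{3/2}$, and so is that of $|u-b|$. We choose a good level in this slab and integrate $\partial_du$ from there, using \eqref{layer} again. We get
\begin{equation}\label{trace}
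\int_{|y'|<2/3}|u(y',y_d)-b|\,dy'\leq C\eps^{1/2}\qquad\text{for all }-4\eps\leq y_d\leq0 .
\end{equation}

\paragraph*{Second step: the potential is almost harmonic outside.}
In $B_{3/4}\cap\{y_d>3\eps\}$ we have $-\Delta u=M^{-1/2}r\rho(z+r\,\cdot)$. By \eqref{flat}, the particles that contribute are at distance at least $\eps r$ from $\Sigma$. By \eqref{zeta} and \eqref{hyp}, there are at most $CMr^d/(\eps r)^2$ of them. Therefore
\begin{equation}\label{mass}
\int_{B_{3/4}\cap\{y_d>3\eps\}}r\rho(z+ry)\,dy\leq\frac{CM}{\eps^2r}\leq C\eps .
\end{equation}

\paragraph*{Third step: reflection.}
Let $\tilde u$ be the function on $B_{2/3}$ that is odd in $y_d$ and equals $u-b$ for $y_d>0$. By \eqref{trace}, its total variation is bounded. For $\varphi\in C_c^\infty(B_{2/3})$, put $\varphi^o(y)=\varphi(y)-\varphi(y',-y_d)$. Then
\[
\int\tilde u\,\Delta\varphi=-\int_{y_d>0}\nabla u\cdot\nabla\varphi^o-\int_{y_d=0}(u-b)\,\partial_d\varphi^o .
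\]
Let $\chi(y_d)$ be a cut-off equal to $0$ for $y_d\leq3\eps$ and to $1$ for $y_d\geq4\eps$, with $|\chi'|\leq C/\eps$. In the first integral on the right, split $\varphi^o=\chi\varphi^o+(1-\chi)\varphi^o$. The first part is estimated by \eqref{mass}. The second has gradient at most $C\|\nabla\varphi\|_{L^\infty}$, because $\varphi^o$ vanishes on $\{y_d=0\}$, and is estimated by \eqref{layer}. The boundary integral is estimated by \eqref{trace}. Altogether,
\[
\Bigl|\int\tilde u\,\Delta\varphi\Bigr|\leq C\eps^{1/2}\|\nabla\varphi\|_{L^\infty}.
\]
Take $s=\eps^{1/(2d+4)}$. In $B_{1/2}$ we have
\[
|\Delta(\tilde u*\eta_s)|\leq C\eps^{1/2}s^{-d-1}=Cs,\qquad\|\tilde u-\tilde u*\eta_s\|_{L^1(B_{1/2})}\leq Cs .
\]
Let $v_0$ be the harmonic function in $B_{1/2}$ with boundary values $\tilde u*\eta_s$. It is odd, and by the maximum principle it differs from $\tilde u*\eta_s$ by at most $Cs$. With \eqref{const} and \eqref{trace}, this gives \eqref{approx} for $v=\sqrt M(b+v_0\one_{y_d>0})$ and $\sigma=1/((2d+2)(2d+4))$.

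Finally, \eqref{approx} and \eqref{model2} give $D(\theta r)\leq C\theta D(r)+C\theta^{-d-1}\sqrt M\omega^\sigma$. We fix $\theta\leq1/9$ so that $C\theta\leq1/2$. \qed

\subsection{Proof of Lemma \ref{cacc}}

The argument is a compactness version of the screening of \cite{SS,AS}. Consider any sequence of data and configurations satisfying \eqref{hyp}, with $\omega\to0$. The numbers $N$, $\beta$, $M$ and $R$ may vary along it. It suffices to find a subsequence along which
\begin{equation}\label{caccgoal}
r^{-d}\cE(B_{r/9}(z))\leq C_1(1+A(r)^2)+o(1)M,
\end{equation}
with $C_1$ independent of the sequence. We omit the index of the sequence, mark limits with the subscript $\infty$, and pass to subsequences freely. We may assume that $z=0$ and that $\Pi$ is fixed. By \eqref{small}, $M/r\to0$.

Let $u=M^{-1/2}(h_r-\fint_{B_1}h_r)$. Then $u\to u_\infty$ weakly in $H^1(B_1)$ and strongly in $L^2(B_1)$. By \eqref{approx}, $u_\infty$ is a model function in $B_{1/2}$. So \eqref{model1} gives
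\begin{equation}\label{limit}
\int_{B_{1/4}}|\nabla u_\infty|^2\leq C\frac{A(r)^2}M+o(1).
\end{equation}

\paragraph*{First step: the charge in a ball.}
By the pigeonhole principle there is an integer $t\in[r/8,r/5]$ such that
\begin{equation}\label{shell}
\cE^+(B_{t+6}\setminus B_{t-6})\leq CMr^{d-1}.
\end{equation}
Let $t/r\to\tau$. Put $I=\{i:x_i\in B_t\}$ and $Q=\rin-\mu\one_{B_t}$. Let $0\leq\chi\leq1$ be a $1$-Lipschitz function equal to $1$ in $B_{t-2}$ and to $0$ outside $B_{t-1}$. Since $\chi Q=\chi(\rho-\mu)$,
\[
Q=-\dv(\chi\nabla h)+S,\qquad S=\nabla\chi\cdot\nabla h+(1-\chi)Q .
\]
The function $S$ vanishes outside $B_{t+1}\setminus B_{t-2}$, and $\|S\|^2\leq CMr^{d-1}$ by \eqref{count2} and \eqref{shell}. Rescale by setting
\[
q=M^{-1/2}rQ(r\,\cdot),\qquad s=M^{-1/2}rS(r\,\cdot),\qquad\xi=\chi(r\,\cdot).
\]
Then $q=-\dv(\xi\nabla u)+s$.

The function $s$ is supported in a shell of thickness $3/r$, and $\|s\|^2\leq Cr$. The trace inequality on spheres gives $|\int s\varphi|\leq C\|\varphi\|_{H^{3/4}(\R^d)}$. By Rellich's theorem, $s\to s_\infty$ \emph{strongly} in $H^{-1}(\R^d)$. Consequently $q$ converges weakly in $H^{-1}$ to
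\[
q_\infty=-\dv(\one_{B_\tau}\nabla u_\infty)+s_\infty .
\]
By \eqref{flat} and \eqref{mass}, $q_\infty$ is supported in the closure of the convex open set $\Pi\cap B_\tau$.

\paragraph*{Second step: a competitor.}
Fix $0<\gamma<1$. Contract $q_\infty$ slightly towards a point of $\Pi\cap B_\tau$, then mollify. This produces $\tilde q_\infty\in C_c^\infty(\Pi\cap B_\tau)$ with the same mass as $q_\infty$ and $\|\tilde q_\infty-q_\infty\|_{H^{-1}}\leq\gamma$. Add to it $o(1)$ times a fixed bump function supported in $\Pi\cap B_\tau$, to obtain $\tilde q$ with $\int\tilde q=\int q$. Set
\[
\nu=\mu\one_{B_t}+\frac{\sqrt M}r\,\tilde q(\cdot/r).
\]
Then $\int\nu=\cN(B_t)$. The second term tends to zero uniformly, and by \eqref{flat} it is eventually supported in $\Sigma\cap B_t$. So $\nu$ is eventually admissible for $U=B_t$.

The function $u^\nu=h^\nu(r\,\cdot)/(r\sqrt M)$ satisfies
\[
-\Delta u^\nu=-\Delta u-q+\tilde q=-\dv\bigl((1-\xi)\nabla u+\one_{B_\tau}\nabla u_\infty\bigr)+e,
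\]
where $e=(\tilde q-q_\infty)+(s_\infty-s)$. The distribution $e$ is supported in $B_{1/2}$ and has mass zero. Eventually $\|e\|_{H^{-1}}\leq2\gamma$. By Poincar\'e's inequality, $|\langle e,\varphi\rangle|\leq C\gamma\|\nabla\varphi\|_{L^2(B_1)}$ for all smooth $\varphi$. Hence $e=-\dv E$, where $E$ vanishes outside $B_1$ and $\|E\|\leq C\gamma$.

We now apply \eqref{proj} and expand the square. The product of $(1-\xi)\nabla u$ and $\one_{B_\tau}\nabla u_\infty$ has integral $o(1)$, because it is supported in a set whose measure tends to zero. Since $\xi=1$ in $B_{1/9}$, we find
\begin{equation}\label{compet}
\|\nabla u^\nu\|^2\leq\|\nabla u\|^2-\int_{B_{1/9}}|\nabla u|^2+\int_{B_{1/4}}|\nabla u_\infty|^2+C\gamma+o(1).
\end{equation}

\paragraph*{Third step: comparison.}
Inequality \eqref{resampleq} holds for $U=B_t$, since $X\in G(z,r)$. Its last three terms are at most $Cr^d$, by \eqref{small}, \eqref{count2} and \eqref{shell}. Inserting \eqref{compet}, we obtain
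\[
r^{-d}\cE(B_{r/9})\leq M\int_{B_{1/9}}|\nabla u|^2+2r^{-d}W_I\leq M\Bigl(\int_{B_{1/4}}|\nabla u_\infty|^2+C\gamma+o(1)\Bigr)+C .
\]
As $\gamma$ is arbitrary, \eqref{limit} gives \eqref{caccgoal}. \qed

\subsection{Proof of Lemma \ref{iterate}}

Let $C_2\geq1$ be large and $\omega_*$ small, both to be chosen. Put $c_*=\omega_*^{1/\alpha}$, $M=C_2M_0$ and $r_j=\theta^jr_0$. Let $J\geq0$ be the first index with $r_J<M^{1/\alpha}R/\omega_*$. If $\omega_*\leq\theta$, then $r_J\geq R$. Both terms of $\omega(r_j)$ are geometric in $j$, and both are at most $\omega_*$ for $j<J$. Hence
\begin{equation}\label{sum}
\omega(r_j)\leq2\omega_*\quad(j<J),\qquad\sum_{j<J}\omega(r_j)^\sigma\leq C\omega_*^\sigma .
\end{equation}
For $j<J$ we also have $r_j\geq1/\omega_*$ and $R^{d-1}r_j\geq R^d+r_j/2$. By \eqref{probG}, for small $\omega_*$,
\[
\sum_{j<J}\PP\bigl(G(z,r_j)^c\bigr)\leq e^{-\beta R^d}\sum_{j<J}Cr_j^de^{-\beta_0r_j/2}\leq e^{-\beta R^d}.
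\]

Assume that $X\in G(z,r_j)$ for all $j<J$, and that $\cE(B_{r_0}(z))\leq M_0r_0^d$. We show by induction that
\begin{equation}\label{induct}
\cE(B_{r_j}(z))\leq Mr_j^d\qquad\text{for }0\leq j\leq J .
\end{equation}
The case $j=J$ then proves the lemma.

Suppose that \eqref{induct} holds up to some $j<J$. Let $a_i$ be the slope $a$ of a minimizer in the definition of $D(r_i)$. In the boundary case $(y_d)_+$ is not constant on any $B_\theta$, and in the interior case $a_i=0$. Using Poincar\'e's inequality for the first bound, we thus have
\[
D(r_0)+|a_0|\leq C\sqrt{M_0},\qquad|a_{i+1}-a_i|\leq C\bigl(D(r_i)+D(r_{i+1})\bigr).
\]
Summing \eqref{decay} and using \eqref{sum} gives $\sum_{i\leq j}D(r_i)\leq C(\sqrt{M_0}+\sqrt M\omega_*^\sigma)$. Therefore
\[
A(r_j)^2\leq\bigl(|a_j|+D(r_j)\bigr)^2\leq C_3\bigl(M_0+M\omega_*^{2\sigma}\bigr),
\]
where $C_3$ does not depend on $j$, $C_2$ or $\omega_*$. Lemma \ref{cacc} with $\kappa=\theta^d/3$ yields
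\[
\cE(B_{r_{j+1}}(z))\leq\Bigl(\theta^{-d}C_1(1+C_3)M_0+\theta^{-d}C_1C_3\,\omega_*^{2\sigma}M+\frac M3\Bigr)r_{j+1}^d,
\]
provided that $2\omega_*\leq\min(\omega_0,\omega_1)$. We take $C_2\geq3\theta^{-d}C_1(1+C_3)$, and $\omega_*$ so small that also $\theta^{-d}C_1C_3\omega_*^{2\sigma}\leq1/3$. This closes the induction. \qed

\subsection{Proof of Proposition \ref{inside}}

It suffices to prove \eqref{insideq} with $3e^{-\beta R^d}$ on the right. The factor $3$ is then removed by replacing $R$ with $CR$, since $\beta\geq\beta_0$. If $R\geq c_*L$, we use \eqref{global}. So let $R<c_*L$.

\paragraph*{First case: $x\in\partial\Sigma$.}
Take $r_0=c_*L$. By \eqref{global} with $T=L^d$, we have $\cE(B_{r_0}(x))\leq Cr_0^d$ outside an event of probability at most $e^{-\beta R^d}$. Lemma \ref{iterate} gives \eqref{insideq} with $2e^{-\beta R^d}$ on the right.

\paragraph*{Second case: $\ell=\dist(x,\partial\Sigma)>0$.}
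Let $z\in\partial\Sigma$ be a nearest point. If $\ell\leq R$, then $B_R(x)\subset B_{2R}(z)$ and we are done. Otherwise, take $r_0=\min(\ell,c_*L)$, and note that $\ell\leq\Lambda L$ implies $\ell\leq Cr_0$. The interior ball $B_{r_0}(x)$ lies in $B_{2\ell}(z)$. By what we have already shown, $\cE(B_{r_0}(x))\leq Cr_0^d$ outside an event of probability at most $2e^{-\beta R^d}$. We apply Lemma \ref{iterate} once more. \qed

\section{Local law outside the droplet}\label{secout}

\begin{theo}\label{main}
There is $C$ such that for all $x$ with $\delta(x)\leq L$, all $R\geq1$ and all $T>0$,
\[
\PP\bigl(\cE(B_R(x))>C(R^d+T)\bigr)\leq e^{-\beta T}.
\]
\end{theo}

Integrating the tail gives, for the same $x$ and $R$,
\begin{equation}\label{moments}
\EE\,e^{c\beta\cE^+(B_R(x))}\leq e^{C\beta R^d}\quad(\beta<\infty),\qquad\|\cE^+(B_R(x))\|_p\leq C_pR^d .
\end{equation}

A ball far from $\Sigma$ offers no room for resampling. We move its particles into the droplet instead. The use of superharmonicity below is close to the isotropic averaging of \cite{Thoma1,Thoma2}.

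\begin{proof}[Proof of Theorem \ref{main}]
It is enough to prove \eqref{insideq} for $x$, again up to a constant factor in the probability, and to apply it with radius $(R^d+T)^{1/d}$. Let $\ell=\delta(x)$, let $z\in\Sigma$ be a nearest point, and let $K$ be a large constant. If $\ell\leq KR$, then $B_R(x)\subset B_{(K+1)R}(z)$ and Proposition \ref{inside} applies. Assume $\ell>KR$.

By Proposition \ref{inside}, the event $G=\{\cE(B_{3\ell}(z))\leq C\ell^d\}$ has probability at least $1-e^{-\beta R^d}$. Let $B=B_{\ell/4}(x)$, $I=\{i:x_i\in B\}$ and $k=|I|$. We have $\zeta\geq c\ell^2$ in $B$. On $G$, it follows from this and \eqref{count2} that
\begin{equation}\label{few}
k\leq C\ell^{d-2},\qquad\cN(B_{2\ell}(z))\leq C\ell^d .
\end{equation}
By \eqref{ball}, there is a ball $B'\subset\Sigma\cap B_\ell(z)$ of radius $c\ell$. We use \eqref{replace} with $\nu_j=|B'|^{-1}\one_{B'}$ for every $j$. On $G$, the three error terms in its second line are at most $Ck\ell$.

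\paragraph*{The gain in energy.}
Let $h_1=h-h^\nu=g*(\rin-\nu)$. Then
\[
\frac12\|\nabla h\|^2-\frac12\|\nabla h^\nu\|^2=\frac12\|\nabla h_1\|^2+\int h^\nu(\rin-\nu).
\]
The function $h^\nu$ is superharmonic in $B_\ell(x)$. Hence $\int h^\nu\rin\geq\int h^\nu\tilde\rho$, where $\tilde\rho=\sum_{i\in I}\eta_\ell(\cdot-x_i)$. The densities $\tilde\rho$ and $\nu$ have equal masses, are supported in $B_{2\ell}(z)$, and are bounded by $Ck\ell^{-d}$. By Poincar\'e's inequality and \eqref{few}, on $G$,
\begin{align*}
\int h^\nu(\rin-\nu)&\geq-Ck\ell^{1-d/2}\|\nabla h^\nu\|_{L^2(B_{2\ell}(z))}\\
&\geq-Ck\ell-Ck\ell^{1-d/2}\|\nabla h_1\|\geq-Ck\ell-\frac14\|\nabla h_1\|^2 .
\end{align*}
For $K$ large, the term $\frac12\sum_{i\in I}\zeta(x_i)$ absorbs $Ck\ell$. Thus, on $G$,
\begin{equation}\label{gain}
H(X)-\overline H\geq Y+ck\ell^2,\qquad\text{where }Y=\frac14\|\nabla h_1\|^2+W_I .
\end{equation}

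\paragraph*{The cost in entropy.}
If $k=0$, then $Y=0$. For a minimizer, \eqref{gain} forces $k=0$. Let now $\beta<\infty$ and fix $k\geq1$. We choose the $k$ indices in $I$ and use \eqref{gain}. By Jensen's inequality, $e^{-\beta\overline H}$ is at most the average of $e^{-\beta H}$ over the new positions in $(B')^k$. The old positions contribute a factor $|B|^k$. By \eqref{few}, the new configuration has at most $C\ell^d$ particles in $B'$. Therefore
\begin{align*}
\PP\bigl(G,\ \cN(B)=k,\ Y>R^d\bigr)&\leq e^{-\beta(R^d+ck\ell^2)}\frac{|B|^k}{|B'|^k}\binom Nk\PP\bigl(x_1,\ldots,x_k\in B',\ \cN(B')\leq C\ell^d\bigr)\\
&\leq e^{-\beta(R^d+ck\ell^2)}\,C^k\,\EE\Bigl[\binom{\cN(B')}k\one_{\cN(B')\leq C\ell^d}\Bigr]\\
&\leq e^{-\beta R^d}\bigl(C\ell^de^{-c\beta_0\ell^2}\bigr)^k .
\end{align*}
For $K$ large, the sum over $k\geq1$ is at most $e^{-\beta R^d}$.

\paragraph*{Conclusion.}
On $G\cap\{Y\leq R^d\}$ we have $\int_B|\nabla h^\nu|^2\leq C\ell^d$. The function $h^\nu$ is harmonic in $B_{\ell/5}(x)$, so $|\nabla h^\nu|\leq C$ in $B_R(x)$. It follows that
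\[
\cE(B_R(x))\leq\int_{B_R(x)}|\nabla h^\nu|^2+\|\nabla h_1\|^2+2W_I\leq CR^d .\qedhere
\]
\end{proof}

\section{Fluctuations at the edge}\label{secfluct}

\subsection{Discrepancy and holes}

\begin{cor}\label{disc}
Let $R,t\geq1$.
\begin{enumerate}
\item If $U\subset\{\delta\leq L\}$ is convex and has diameter at most $R$, then
\[
\PP\bigl(|\cN(U)-\mu(U)|>CtR^{d-1}\bigr)\leq e^{-\beta t^2}.
\]
\item If $x\in\Sigma$ and $C\leq R\leq L$, then $\PP(\cN(B_R(x))=0)\leq e^{-c\beta R^{d+2}}$.
\end{enumerate}
\end{cor}

\begin{proof}
Cover $\partial U$ by $J\leq CR^{d-1}$ unit balls with centers $y_j\in\partial U$. Let $\varphi=\one_U*\eta$. The functions $\one_U$, $\varphi$ and $\varphi*\eta$ agree outside $\partial U+B_1$, and
\[
\sum_i\varphi*\eta(x_i)-\int\varphi\mu=\int\nabla\varphi\cdot\nabla h .
\]
With \eqref{count}, this gives
\[
|\cN(U)-\mu(U)|\leq C\sum_j\cE^+(B_3(y_j))^{1/2}\leq CJ\,Y^{1/2},\qquad Y=\frac1J\sum_j\cE^+(B_3(y_j)).
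\]
By \eqref{moments} and convexity, $\EE e^{c\beta Y}\leq e^{C\beta}$, and $Y\leq C$ if $\beta=\infty$. Markov's inequality proves the first claim.

For the second, use \eqref{ball} to find $B_{cR}(y)\subset\Sigma\cap B_{R/2}(x)$, and let $\varphi=\eta((\cdot-y)/(cR))$. If $B_R(x)$ contains no particle, then
\[
cR^d\leq\int\varphi\mu=-\int\nabla\varphi\cdot\nabla h\leq CR^{d/2-1}\cE(B_R(x))^{1/2}.
\]
So $\cE(B_R(x))\geq cR^{d+2}$, and Theorem \ref{main} applies.
\end{proof}

\subsection{Smooth linear statistics}

From now on $\alpha=1$ and $\Sigma=L\Sigma_0$, where $\Sigma_0$ is the closure of a bounded connected $C^3$ domain. Constants may depend on $\Sigma_0$.

\begin{theo}\label{rigid}
Let $z\in\partial\Sigma$ and $1\leq R\leq L$. Let $\varphi\in C^3_c(B_R(z))$ satisfy $|\nabla^k\varphi|\leq R^{-k}$ for $0\leq k\leq3$. Then for all $1\leq p<\infty$,
\[
\Bigl\|\sum_i\varphi(x_i)-\int\varphi\mu\Bigr\|_p\leq C_pR^{d-2}.
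\]
\end{theo}

We use two classical facts on $C^3$ domains. The first is the $C^{2,1/2}$ Schauder estimate for the Dirichlet and Neumann problems \cite[Chapter 6]{GT}. The second is that the Poisson kernel of each component of $\R^d\setminus\Sigma$ is at most $C\min(|x-y|,L)^{1-d}$; see \cite{Widman}, with a Kelvin transform for the unbounded component.

A \emph{domain of size $r$} is a connected open set $\Omega\subset\Sigma$ such that $r^{-1}\Omega$ has diameter and $C^3$ character bounded by a constant. An \emph{atom of size $r$} is a measure $\lambda=a_0\one_\Omega\,dx+a_1\,dS|_{\partial\Omega}$ of mass zero, where $\Omega$ is such a domain and
\begin{equation}\label{atom}
r^2\|a_0(r\,\cdot)\|_{C^{0,1/2}(r^{-1}\overline\Omega)}+r\|a_1(r\,\cdot)\|_{C^{1,1/2}(r^{-1}\partial\Omega)}\leq1 .
\end{equation}

\begin{lem}[estimate for atoms]\label{atoms}
If $\lambda$ is an atom of size $r$, with $1\leq r\leq L$, then $\|\int h\,d\lambda\|_p\leq C_pr^{d-2}$.
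\end{lem}

\begin{proof}
Solve $-\Delta v=a_0$ in $\Omega$ with $\partial_nv=a_1$ on $\partial\Omega$. Then $\int h\,d\lambda=\int_\Omega\nabla v\cdot\nabla h$, and the Schauder estimate gives $|\nabla v|+r|\nabla^2v|\leq C/r$.

Let $\chi=\min(1,(\dist(\cdot,\Omega^c)-4)_+)$. For a small constant $c$, Lemma \ref{transport} applies to $\psi=c\chi\nabla v/\mu$. Since $|\nabla\mu|\leq C/L$ in $\Omega$,
\[
m_6\leq m:=Cr^{-2}\one_{\Omega+B_6}+Cr^{-1}\one_{\partial\Omega+B_{11}} .
\]
The remaining part $\int_\Omega(1-\chi)\nabla v\cdot\nabla h$ is also bounded by $C\int m\,d\cE^+$. Lemma \ref{transport} holds for every $T>0$, so
\[
\Bigl\|\int h\,d\lambda\Bigr\|_p\leq C\Bigl\|\int m\,d\cE^+\Bigr\|_p+C_p .
\]
The two sets in the definition of $m$ are covered by $Cr^d$ and $Cr^{d-1}$ unit balls respectively. We conclude by \eqref{moments} and Minkowski's inequality.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
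As in \cite{AHM,LS}, we replace $\varphi$ outside $\Sigma$ by a harmonic function. Put $s(x)=\min(R+|x-z|,L)$.

\paragraph*{First step: harmonic extension.}
There is a bounded continuous function $\Psi$, equal to $\varphi$ in $\Sigma$ and harmonic outside, with zero flux at infinity, such that
\begin{equation}\label{Psi}
|\Psi(x)|\leq C(R/s(x))^{d-1}.
\end{equation}
For $d=2$, take the bounded harmonic extension. Then \eqref{Psi} follows from the maximum principle and the bound on the Poisson kernel. For $d\geq3$, the extension that decays at infinity satisfies \eqref{Psi} for the same reasons, so its flux is $O(R^{d-1}/L)$. The function that vanishes on $\Sigma$, is harmonic outside and tends to $1$ at infinity has flux comparable to $L^{d-2}$. Adding $O((R/L)^{d-1})$ times this function cancels the flux.

By the Schauder estimate, the bound \eqref{Psi} also holds for the scale invariant $C^{2,1/2}$ norm of $\Psi$ in $B_{cs(x)}(x)$, on each side of $\partial\Sigma$. The measure $\lambda=-\Delta\Psi$ consists of $-\Delta\varphi\,\one_\Sigma\,dx$ and of the jump of the normal derivative of $\Psi$ on $\partial\Sigma$. It has mass zero, and $\Psi-g*\lambda$ is constant. Since $\rho-\mu$ also has mass zero,
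\begin{equation}\label{decomp}
\sum_i\varphi(x_i)-\int\varphi\mu=\int h\,d\lambda+\sum_ie(x_i),\qquad e=\varphi-\Psi*\eta .
\end{equation}

\paragraph*{Second step: decomposition into atoms.}
Where $s$ is comparable to $r$, the densities of $\lambda$ satisfy \eqref{atom} with $C(R/r)^{d-1}$ on the right. If $R\geq cL$, then $\lambda$ is a bounded multiple of an atom of size $L$, and Lemma \ref{atoms} applies directly.

Otherwise, let $r_j=2^jR$, and let $J$ be the last index with $r_J\leq cL$. For $c$ small and $j\leq J$, there is a domain of size $r_j$ whose closure contains $\Sigma\cap B_{2r_j}(z)$. Let $\chi_j$ be a smooth cut-off at scale $r_j$, equal to $1$ in $B_{r_j/2}(z)$ and supported in $B_{r_j}(z)$. Let $b_j$ be a translate of $\eta_{cr_j}$ supported in $\Sigma\cap B_{r_j}(z)$. Set
\[
\lambda_j=\chi_j\lambda-\Bigl(\int\chi_j\,d\lambda\Bigr)b_j .
\]
Since $\lambda$ has mass zero, a sum over dyadic annuli gives
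\[
\Bigl|\int\chi_j\,d\lambda\Bigr|=\Bigl|\int(1-\chi_j)\,d\lambda\Bigr|\leq\frac{CR^{d-1}}{r_j}.
\]
With $\lambda_{-1}=0$, it follows that $\lambda_j-\lambda_{j-1}$ is $C(R/r_j)^{d-1}$ times an atom of size $r_j$. Likewise, $\lambda-\lambda_J$ is $C(R/L)^{d-1}$ times an atom of size $L$, with $\Omega$ the interior of $\Sigma$. By Lemma \ref{atoms},
\[
\Bigl\|\int h\,d\lambda\Bigr\|_p\leq C_p\Bigl(\sum_{j=0}^J\frac{R^{d-1}}{r_j}+\frac{R^{d-1}}L\Bigr)\leq C_pR^{d-2}.
\]

\paragraph*{Third step: the remainder.}
We split the last sum in \eqref{decomp} into three regions.

If $B_1(x)\subset\Sigma$, then $|e(x)|\leq CR^{-2}\one_{B_{R+1}(z)}(x)$, because $\eta$ is radial. By \eqref{count} and \eqref{moments}, these points contribute at most $C_pR^{d-2}$.

If $\delta(x)>L$, then $|e(x)|\leq C(R/L)^{d-1}$. By \eqref{zeta}, this region contains at most $C\cE(\R^d)/L^2$ particles. By \eqref{global}, they contribute at most $C_pR^{d-1}/L\leq C_pR^{d-2}$.

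In the remaining region,
\[
|e(x)|\leq CR^{d-1}s(x)^{-d}(1+\delta(x)).
\]
Indeed, $\varphi-\Psi$ vanishes on $\Sigma$, both functions satisfy \eqref{Psi}, and both have gradient at most $CR^{d-1}s^{-d}$. Moreover, for $\delta(x)\leq L$,
\[
\|\cN(B_1(x))\|_p\leq C_pe^{-c_p\delta(x)^2}.
\]
To see this, note that for $\delta(x)\geq2$ a particle in $B_1(x)$ forces $\cE(B_1(x))\geq c\delta(x)^2$, and use Theorem \ref{main}, \eqref{count} and the Cauchy--Schwarz inequality. We cover the region by unit balls with bounded overlap. If $\bar x\in\partial\Sigma$ is nearest to a center $x$, then $s(\bar x)\leq Cs(x)(1+\delta(x))$. The Gaussian factor absorbs all powers of $1+\delta(x)$, so this region contributes at most
\[
C_p\int_{\partial\Sigma}R^{d-1}s^{-d}\,dS\leq C_pR^{d-2}.\qedhere
\]
\end{proof}

\end{document}
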